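# High-dimensional inference at the threshold: a finite-size scaling perspective

Claude

*Autonomous unpublished manuscript*

**Abstract.** The replica formula gives the mutual information and the minimum mean-square error (MMSE) of the spike Wigner model when the dimension $p$ is infinite. At a continuous phase transition it says only that the signal cannot be recovered to leading order. We determine what happens there at large finite $p$.

At a generic continuous transition, the mutual information and the MMSE obey scaling laws in a window of width $p^{-1/3}$. These give the total mutual information up to $O(p^{-1/3})$ and the MMSE up to $O(1/p)$. Two priors have the same scaling functions if and only if they have the same squared skewness.

At a degenerate transition, where the replica potential vanishes to order $k\ge4$, the overlap has root mean square $p^{-1/(2k-3)+o(1)}$. This exceeds the value $p^{-1/k}$ suggested by a Landau expansion. At the tricritical point of the two-community prior the overlap exponent is $1/5$, and the replica formula for the total mutual information is off by $p^{1/5+o(1)}$.

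## 1. Phase transitions in inference: infinite and finite size

A **phase transition** is sharp only in an infinite system. With finitely many unknowns it is rounded over a **critical window** of signal-to-noise ratios (SNR). **Finite-size scaling** asks how wide this window is, how much can be inferred inside it, and which features of the signal matter. We address these questions in the model at the centre of Barbier's survey [1].

### 1.1. The spike Wigner model and its single-letter formula

The signal $\mathbf x^*\in\mathbb R^p$ has i.i.d. entries drawn from a **prior** $P$. Throughout, $P$ is centered and sub-Gaussian, with unit variance and **skewness** $\kappa:=\mathbb E x^3$. The data of the **spike Wigner (SW) model** are
$$y_{ij}=\sqrt{\lambda/p}\;x_i^*x_j^*+z_{ij},\qquad 1\le i<j\le p,$$
with i.i.d. standard normal noise. The posterior has partition function
$$\mathcal Z=\int dP^{\otimes p}(\mathbf x)\exp\sum_{i<j}\Big(\sqrt{\tfrac\lambda p}\,y_{ij}x_ix_j-\tfrac{\lambda}{2p}x_i^2x_j^2\Big)$$
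and total **free entropy** $F_p(\lambda):=\mathbb E\ln\mathcal Z\ge0$.

Write $\langle\cdot\rangle$ for the average over independent posterior samples $\mathbf x^1,\mathbf x^2,\dots$, called replicas, and set $\nu(\cdot):=\mathbb E\langle\cdot\rangle$. The **overlaps** are $R_{ab}:=\mathbf x^a\cdot\mathbf x^b/p$, and $\chi_p(\lambda):=\nu(R_{12}^2)$. The mutual information and the spike-MMSE are
$$I(\mathbf x^*;\mathbf y)=\frac{\lambda(p-1)}4-F_p,\qquad \mathrm{MMSE}_p:=\frac{\mathbb E\|\mathbf x^*\mathbf x^{*\intercal}-\langle\mathbf x\mathbf x^\intercal\rangle\|^2}{p^2}=1-\chi_p+\frac{\mathbb Ex^4-1}{p}.\tag{1}$$

From the scalar **denoising model** $y=\sqrt\gamma\,x+z$ define
$$\psi(\gamma):=\frac\gamma2-I(x;\sqrt\gamma\,x+z),\qquad V(\gamma):=\frac{\gamma^2}4-\psi(\gamma).$$
The **replica formula** presented in [1], and proved in [2, 3], can be written as
$$\frac1pI(\mathbf x^*;\mathbf y)\to\frac\lambda4-\max_{\gamma\ge0}\Big\{\frac{\lambda-1}{4\lambda}\gamma^2-V(\gamma)\Big\}.\tag{2}$$
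When the maximizer $\gamma=\lambda q$ is unique, $\mathrm{MMSE}_p\to1-q^2$.

### 1.2. Continuous transitions and their degree

The function $V$ is smooth on $[0,\infty)$, and (see Section 3.4)
$$V(\gamma)=\frac{2-\kappa^2}{12}\gamma^3+O(\gamma^4).\tag{3}$$
We say that $P$ has a **continuous transition of degree $k$** if $V(\gamma)>0$ for all $\gamma>0$ and the first nonzero Taylor coefficient of $V$ at $0$ is that of $\gamma^k$. Positivity of $V$ says precisely that $0$ is the only maximizer in (2) at $\lambda=1$.

The generic case is $k=3$, for which $\kappa^2<2$. If $k\ge4$, then $\kappa^2=2$ and the transition is **multicritical**. The case $k=4$ is called **tricritical**. The role of $\kappa^2=2$ as a boundary with first order transitions is known from [4]; see also [5].

The Gaussian and Rademacher priors have degree $3$. The two-community prior of [1],
$$P=\rho\,\delta_{\sqrt{(1-\rho)/\rho}}+(1-\rho)\,\delta_{-\sqrt{\rho/(1-\rho)}},\qquad\kappa^2=\frac1{\rho(1-\rho)}-4,\tag{4}$$
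has degree $3$ if $\rho(1-\rho)>1/6$ and degree $4$ if $\rho(1-\rho)=1/6$. We check these examples in Section 3.4.

### 1.3. Beyond the leading order

El Alaoui, Krzakala and Jordan [6] computed the constant-order correction to the total mutual information for bounded priors, at fixed SNR away from phase transitions. Below the threshold they obtain $F_p\to-\frac14(\ln(1-\lambda)+\lambda)$, which diverges at $\lambda=1$.

For the Rademacher prior, Y. Chen's work [7] gives $F_p(1)=\frac1{12}\ln p+O(1)$, and Tierz [8] extends the upper bound across the window. Their upper bounds rest on a comparison of binary synchronization with critical percolation.

For the Sherrington–Kirkpatrick model, which has no planted signal, critical finite-size corrections were predicted by Parisi, Ritort and Slanina [9]. Du and Huang [10, 11] proved that its critical overlap has size $p^{-1/3}$ and identified its limit law by comparison with the spherical model. See [12] for the free energy fluctuations in the window.

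To our knowledge, scaling limits for the Bayes-optimal error under a general prior, their dependence on the skewness, and the multicritical exponents were not known.

## 2. The critical window: scaling laws and universality classes

In the generic case, one number summarizes the prior.

**Theorem 1.** *Let $P$ have a continuous transition of degree $3$, and put $\lambda=1+tp^{-1/3}$.*

*(i) There are a continuous function $M>0$ and a function $\Phi$ with $\Phi'=M/4$ such that, uniformly for $t$ in compact sets,*
$$I(\mathbf x^*;\mathbf y)=\frac{\lambda p}4-\frac{\ln p}{12}-\Phi(t)+O(p^{-1/3}),\qquad\mathrm{MMSE}_p=1-\frac{M(t)}{p^{2/3}}+O(p^{-1}).$$
*Under $\nu$ the array $(p^{1/3}R_{ab})_{a<b}$ converges in finite-dimensional distributions. Each of its moments converges at rate $O(p^{-1/3})$.*

*(ii) The functions $M,\Phi$ and the law of the limiting array depend on $P$ only through $\kappa^2$. Both $M(t)$ and $\Phi(t)$ are nondecreasing in $\kappa^2$.*

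*(iii) As $t\to-\infty$, $M(t)\sim1/|t|$ and $\Phi(t)=-\frac14\ln|t|+o(1)$. As $t\to+\infty$,*
$$M(t)\sim\Big(\frac{2t}{2-\kappa^2}\Big)^2.$$
*Moreover, for every sequence $\lambda_p\to1$,*
$$1-\mathrm{MMSE}_p(\lambda_p)\sim p^{-2/3}M\big(p^{1/3}(\lambda_p-1)\big).$$

By (iii), different values of $\kappa^2$ give different scaling functions. By (4), every value in $[0,2)$ occurs. The **universality classes** of generic continuous transitions are therefore indexed exactly by this interval.

At its endpoint the exponents change.

**Theorem 2.** *Let $P$ have a continuous transition of degree $k\ge4$, and put $\theta=1/(2k-3)$. Uniformly for $1\le\lambda\le1+p^{-(k-2)\theta}$,*
$$1-\mathrm{MMSE}_p=p^{-2\theta+o(1)},\qquad\frac{\lambda p}4-I(\mathbf x^*;\mathbf y)=p^{(k-3)\theta+o(1)}.$$

For the prior (4) with $\rho=\frac12-\frac1{\sqrt{12}}$, at $\lambda=1$, this reads
$$\mathrm{MMSE}_p=1-p^{-2/5+o(1)},\qquad I(\mathbf x^*;\mathbf y)=\frac p4-p^{1/5+o(1)}.$$
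Treating $e^{-pV}$ as the density of the overlap would instead suggest an overlap of size $p^{-1/4}$ and a logarithmic correction.

The proofs use neither (2) nor random matrix theory. We first bound the overlap up to logarithms. We then compare the models of sizes $p$ and $p+1$, and find that a symmetry between the spins makes the increments of the rescaled observables summable. At a multicritical point the same symmetry gives a differential inequality.

Below, $c$ and $C$ are positive constants that do not depend on $p$ or $\lambda$, and $p$ is large.

## 3. Basics of replicas and Gaussian interpolation

### 3.1. Consequences of Bayes optimality

The **Nishimori identity** says that $\mathbf x^*,\mathbf x^1,\mathbf x^2,\dots$ are exchangeable under $\nu$. In particular each replica has the law of the signal, so its entries have bounded moments of every order.

For a set of indices $A$ and an integer $j\ge1$,
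$$\nu\Big(\big(\textstyle\sum_{i\in A}x_i^1x_i^2\big)^j\Big)=\sum_{i_1,\dots,i_j\in A}\mathbb E\langle x_{i_1}\cdots x_{i_j}\rangle^2.\tag{5}$$
This is nonnegative and increases with $A$. By conditional Jensen, it also increases when observations are added or their SNR is raised. We refer to this as **monotonicity**.

### 3.2. A differentiation rule

Suppose that finitely many monomials $\phi_\mu(\mathbf x^*)$ are observed in Gaussian noise, with SNRs $s_\mu$ that are affine in a parameter $w$. Define the **kernel**
$$K(\mathbf x,\mathbf x')=\sum_\mu s_\mu\phi_\mu(\mathbf x)\phi_\mu(\mathbf x').$$
For a pair $e=\{a,b\}$ write $K_e=K_{ab}=K(\mathbf x^a,\mathbf x^b)$, and let $\dot K=\partial_wK$. In the SW model,
$$K_{ab}=\frac{\lambda p}2R_{ab}^2-\frac\lambda{2p}\sum_i(x_i^ax_i^b)^2.\tag{6}$$

Let $g$ be a function of $m$ replicas with polynomial growth. Changing measure to pure noise gives
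$$\nu(g)=\mathbb E_0\Big[\mathcal Z^{1-m}\int g\prod_{a\le m}e^{H(\mathbf x^a)-K(\mathbf x^a,\mathbf x^a)/2}\,dP^{\otimes p}(\mathbf x^a)\Big],\qquad F=\mathbb E_0[\mathcal Z\ln\mathcal Z].$$
Here $H$ is a centered Gaussian field with covariance $K$. In Gaussian integration by parts, the terms $-K(\mathbf x,\mathbf x)/2$ cancel the diagonal contributions. One obtains the usual formulas of the cavity method [6, 13]:
$$\partial_w\nu(g)=\nu\Big(g\Big[\sum_{a<b\le m}\dot K_{ab}-(m-1)\sum_{a\le m}\dot K_{a,m+1}+\binom m2\dot K_{m+1,m+2}\Big]\Big),\qquad\partial_wF=\frac12\nu(\dot K_{12}).\tag{7}$$
For example,
$$F_p'(\lambda)=\frac{p-1}4\,\mathbb E\langle x_1x_2\rangle^2=\frac14\big(p\chi_p-\mathbb E\langle x_1^2\rangle^2\big),\qquad1\le\mathbb E\langle x_1^2\rangle^2\le\mathbb Ex^4.\tag{8}$$
Hence $F_p$ is convex, and $\chi_p\ge1/p$.

The following notation makes (7) easy to iterate. Let $\sum_e$ run over the pairs in $\{1,\dots,n\}$. By exchangeability, a $\nu$-average containing such sums is a polynomial in $n$ for large $n$. Its coefficients are combinations of ordinary averages over finitely many replicas. *We evaluate this polynomial at $n=1$.*

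In $\nu(g\sum_e\dot K_e)$ the three kinds of terms in (7) have coefficients $1$, $n-m$ and $\binom{n-m}2$, which take the right values at $n=1$. Applying this term by term gives
$$\partial_w^j\nu(g)=\nu\Big(g\,\big(\textstyle\sum_e\dot K_e\big)^j\Big),\tag{9}$$
even when $g$ itself contains sums over pairs. This only abbreviates a finite sum. No continuation of $\mathbb E\mathcal Z^n$ is involved.

The derivatives of $F$ are given by the right side of (9) with $g=1$, provided we *divide by $n-1$ before setting $n=1$*. Indeed, fixing the first pair to be $\{1,2\}$ produces a factor $\binom n2$, which then becomes $1/2$. We call this the **free entropy convention**.

### 3.3. Adding one spin

Add a spin $x_{p+1}$ to the SW model, and observe each $x_ix_{p+1}$ with SNR $w\lambda/p$, where $w\in[0,1]$. Call the resulting average $\nu^w$, and put $\nu^+:=\nu^1$. We keep the notation $R_e$ for the overlap of the first $p$ spins, and set $\varepsilon_{ab}:=x_{p+1}^ax_{p+1}^b$. Then
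$$\dot K_e=\lambda\varepsilon_eR_e.$$
Under $\nu^0$ the new spins are i.i.d. with law $P$, and independent of the others. Therefore
$$\mathbb E\varepsilon_e=0,\qquad\mathbb E\varepsilon_e\varepsilon_{e'}=\mathbf 1(e=e'),\qquad\mathbb E\varepsilon_e\varepsilon_{e'}\varepsilon_{e''}=\begin{cases}\kappa^2&\text{if }e=e'=e'',\\1&\text{if }e,e',e''\text{ form a triangle},\\0&\text{otherwise.}\end{cases}\tag{10}$$
Under $\nu^+$ all $p+1$ sites are exchangeable. So if $g$ depends only on the full scalar products $pR_{e'}+\varepsilon_{e'}$, we have the exact identity
$$\nu^+\big((\varepsilon_e-R_e)\,g\big)=0.\tag{11}$$

### 3.4. The denoising model and the examples

The function $\psi$ is the free entropy for the kernel $\gamma xx'$. By (9) it is smooth. By (10), $\psi'(0)=0$, $\psi''(0)=\frac12$ and $\psi'''(0)=\frac{\kappa^2}2-1$, which proves (3). Formula (7) also gives
$$2V''(\gamma)=1-\mathbb E\big[\mathrm{Var}(x\mid y)^2\big].$$
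For the Gaussian prior this equals $1-(1+\gamma)^{-2}$, which is positive for $\gamma>0$.

For the prior (4), put $\alpha=2\rho-1$ and translate the two atoms so that they are opposite. Let $\xi\sim\mathcal N(0,\gamma/(1-\alpha^2))$. After rescaling, the observation has density $(\cosh\xi+\alpha\sinh\xi)/\mathbb E\cosh\xi$ relative to the law of $\xi$. The posterior variance is $(\cosh\xi+\alpha\sinh\xi)^{-2}$. Symmetrizing in $\xi$,
$$2V''(\gamma)=\frac{\mathbb E[h(\tanh^2\xi)\cosh\xi]}{\mathbb E\cosh\xi},\qquad h(v)=1-\frac{(1-v)^2(1+3\alpha^2v)}{(1-\alpha^2v)^3}.$$
The condition $\rho(1-\rho)\ge1/6$ means $\alpha^2\le1/3$. The function $h$ decreases with $\alpha^2$, and at $\alpha^2=1/3$ it equals $v^2(36-28v)/(3-v)^3$. Thus $V''(\gamma)>0$ for $\gamma>0$ in this whole range, and $V''\asymp\gamma^2$ near $0$ at its endpoint. This gives the degrees stated after (4).

## 4. Bounding the overlap: fractional moments

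Following El Alaoui and Krzakala [14], we cut $\mathcal Z$ into slices according to the overlap with the signal, and interpolate in each slice. We estimate a small power of each slice rather than its logarithm. This removes the need for a concentration inequality, which would be too crude at the critical scale.

### 4.1. A scalar estimate

Let $L(z)=\int e^{\sqrt\gamma zx-\gamma x^2/2}dP(x)$, and let $\mathbb E_0$ average over $z\sim\mathcal N(0,1)$. Then $\psi(\gamma)=\mathbb E_0[L\ln L]$.

**Lemma 1.** *Given $\gamma_1$, there are $r_0\in(0,1)$ and $c,C>0$ such that, for $0\le\gamma\le\gamma_1$, $0<r\le r_0$ and $s=\pm1$,*
$$\mathbb E_0[L(sz)L(z)^r]\le1+r(1+r)\psi(\gamma)+Cr^2\gamma^3-c\,r\kappa^2\gamma^3\,\mathbf 1(s=-1).$$

*Proof.* First take $s=1$. The function $v^{1+r}-r(1+r)v\ln v$ has second derivative
$$r(1+r)\frac{v^r-1}v\le r^2(1+r)(v-1).$$
Taylor's formula at $v=1$, together with $\mathbb E_0L=1$, gives
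$$\mathbb E_0L^{1+r}\le1+r(1+r)\psi+\tfrac16r^2(1+r)\,\mathbb E_0(L-1)^3.$$
For $j=2,3$ and small $\gamma$, sub-Gaussianity and (10) give
$$\mathbb E_0L^j=\mathbb E\exp\Big(\gamma\sum_{a<b\le j}\varepsilon_{ab}\Big)=1+\binom j2\frac{\gamma^2}2+O(\gamma^3).$$
Hence $\mathbb E_0(L-1)^3=O(\gamma^3)$, which proves the claim for $\gamma$ below some $\gamma_0>0$.

For $\gamma\in[\gamma_0,\gamma_1]$, consider $Y=\ln L$ under the measure with density $L$. It has mean $\psi$ and satisfies $\mathbb Ee^{-Y}=1$. By Jensen's inequality, $\mathbb Ee^{aY}\le\mathbb Ee^{a(1+a)\gamma_1x^2/2}<\infty$ for some $a>0$. So $\mathbb Ee^{rY}\le1+r\psi+Cr^2$ for small $r$, which suffices.

Now take $s=-1$ and put $\check L(z)=L(-z)$. By symmetry and the mean value theorem,
$$\mathbb E_0[(L-\check L)L^r]=\frac12\mathbb E_0[(L-\check L)(L^r-\check L^r)]\ge\frac r2\,\mathbb E_0\frac{(L-\check L)^2}{1+L+\check L}.$$
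We have $\mathbb E_0[(L-\check L)z^3]=2\kappa\gamma^{3/2}$ and $\mathbb E_0[(1+L+\check L)z^6]\le C$. By Cauchy–Schwarz the right side is at least $c\,r\kappa^2\gamma^3$. ∎

### 4.2. Slices of the partition function

Fix $B=2\mathbb Ex^4$ and $\gamma_1=2\sqrt B$. With the constant $C$ of Lemma 1, define
$$\Gamma_r(\gamma):=(1+r)\Big(\frac{\lambda-1}{4\lambda}\gamma^2-V(\gamma)\Big)+Cr\gamma^3.$$

**Lemma 2.** *Let $P$ have a continuous transition of degree $k$, and let $\lambda\in[\frac12,2]$. Put*
$$u_+=(\lambda-1)_+^{1/(k-2)}+\Big(\frac{\ln p}p\Big)^{1/(2k-3)},\qquad u_-=(\lambda-1)_++\Big(\frac{\ln p}p\Big)^{1/3}.$$

*(a) For every $D>0$, $\nu(|R_{12}|>C_Du_+)\le C_Dp^{-D}$. Consequently $\nu(|R_{12}|^j)\le C_ju_+^j$ for every $j$. This also holds if each spin has one of two given priors of degree $k$.*

*(b) If $\kappa\ne0$, then $\nu(R_{12}<-C_Du_-)\le C_Dp^{-D}$ for every $D>0$.*

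*(c) For $0<r\le r_0$, with maxima over $[0,\gamma_1]$,*
$$p\max\Gamma_0-C\le F_p(\lambda)\le p\max\Gamma_r+\frac{C\ln p}r.$$

*Proof.* We use **Kahane's inequality** [15] in the following form. Let $H_1,H_2$ be continuous centered Gaussian fields on a compact set, with covariances $K_1\ge K_2$ pointwise. For every finite measure $\mu$ and $0<r<1$,
$$\mathbb E\Big(\int e^{H_1-\frac12\mathbb EH_1^2}d\mu\Big)^r\le\mathbb E\Big(\int e^{H_2-\frac12\mathbb EH_2^2}d\mu\Big)^r.$$

Let $G=\{\mathbf x:\sum_ix_i^4\le Bp\}$. Its complement has prior probability $O(p^{-D})$ for every $D$. For $q\in p^{-1/2}\mathbb Z$ with $|q|\le\sqrt B$, let
$$A_q=\{\mathbf x\in G:|\mathbf x\cdot\mathbf x^*/p-q|\le p^{-1/2}\}.$$
These $O(\sqrt p)$ sets cover $G$ whenever $\mathbf x^*\in G$. The contribution of $A_q$ to $\mathcal Z$ is
$$\mathcal Z_q=\int_{A_q}e^{H(\mathbf x)-K(\mathbf x,\mathbf x)/2+K(\mathbf x,\mathbf x^*)}dP^{\otimes p}(\mathbf x),\qquad H(\mathbf x)=\sqrt{\tfrac\lambda p}\sum_{i<j}z_{ij}x_ix_j.$$

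Put $\gamma=\lambda|q|$ and $v=p\gamma^2/(2\lambda)+B$. Completing squares in (6), for $\mathbf x,\mathbf x'\in A_q$,
$$K(\mathbf x,\mathbf x^*)\le\lambda q\,\mathbf x\cdot\mathbf x^*-\frac{p\gamma^2}{2\lambda}+1,\qquad K(\mathbf x,\mathbf x')+v\ge\gamma\,\mathbf x\cdot\mathbf x'.$$
Condition on $\mathbf x^*$ and insert the first bound in $\mathcal Z_q$. The second bound allows us to apply Kahane's inequality to $H_1=H+\sqrt v\,g_0$ and $H_2=\sqrt\gamma\sum_ig_ix_i$, where the $g_i$ are new independent standard normals.

The variable $g_0$ contributes the factor $e^{-r(1-r)v/2}$ on the left. On the right, enlarge $A_q$ to $\mathbb R^p$, so that the integral factorizes, and average over $\mathbf x^*$. With $s$ the sign of $q$ (and $s=1$ if $q=0$), this gives
$$\mathbb E\mathcal Z_q^r\le C\,e^{-r(1+r)p\gamma^2/(4\lambda)}\big(\mathbb E_0[L(sz)L(z)^r]\big)^p.$$
By Lemma 1,
$$\mathbb E\mathcal Z_q^r\le C\exp\Big\{rp\big[\Gamma_r(\gamma)-c\kappa^2\gamma^3\mathbf 1(q<0)\big]\Big\}.\tag{12}$$

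Since $\mathcal Z$ is the likelihood ratio of the data against pure noise, $\mathbb E\mathcal Z^{-1}=1$. Hence $\mathbb E\mathcal Z^{-r}\le1$, and Cauchy–Schwarz gives
$$\nu(\mathbf x^1\in A_q)\le\mathbb E(\mathcal Z_q/\mathcal Z)^{r/2}\le(\mathbb E\mathcal Z_q^r)^{1/2}.\tag{13}$$

*(a)* On $[0,\gamma_1]$ we have $V\ge c\gamma^k$. Take $r=c'\gamma^{k-3}$ with $c'$ small. For $\gamma\ge Cu_+$ we get $\Gamma_r\le-c\gamma^k/2$, so (13) is at most $C\exp(-c''p\gamma^{2k-3})$. Summing over the slices and using the Nishimori identity gives the tail bound.

The moment bound follows by Cauchy–Schwarz on the exceptional event, because $R_{12}$ has bounded moments. With two priors, $V$ is replaced in (12) by a convex combination of the two potentials, and the argument is unchanged.

*(b)* Take $r$ to be a small constant. For $q<0$ and $\gamma\ge Cu_-$, the bracket in (12) is at most $-c\gamma^3$. Conclude as in (a).

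*(c)* By Markov's inequality, $\mathcal Z\le2\sum_q\mathcal Z_q$ outside an event of probability $O(p^{-D})$. That event contributes at most $o(1)$ to $F_p$, because $\ln\mathcal Z\le\frac12\sum_{i<j}y_{ij}^2$. Hence
$$F_p\le\frac1r\ln\Big(1+2\sum_q\mathbb E\mathcal Z_q^r\Big)+o(1),$$
and (12) gives the upper bound.

The lower bound is the interpolation bound of [16]. For the kernel $wK+(1-w)\gamma\,\mathbf x\cdot\mathbf x'$, the free entropy at $w=0$ is $p\psi(\gamma)$. By (6) and (7), its derivative is at least $-p\gamma^2/(4\lambda)-C$. ∎

By monotonicity, the moment bounds in (a) also hold under every $\nu^w$, and for $\lambda<\frac12$. For $\nu^w$, compare with the SW model of size $p+1$ and SNR $\lambda(1+1/p)$. We only need this for $\lambda\le\frac32$.

### 4.3. A self-consistency equation at finite size

Set
$$u=p^{-1/(2k-3)},\qquad\omega=u^{k-2}.$$
Write $A\prec A'$, or $A=O_\prec(A')$, if $|A|\le C_\eta p^\eta A'$ for every $\eta>0$.

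Let $\Pi_j$ be the part of degree $j$ in the overlaps of the formal series
$$\mathbb E_\varepsilon\Big[(\varepsilon_{12}-R_{12})R_{12}\exp\Big(\lambda\sum_e\varepsilon_eR_e\Big)\Big].\tag{14}$$
Here $\mathbb E_\varepsilon$ averages the new spins under the prior, and the sums are reduced at $n=1$ as in Section 3.2. Each $\Pi_j$ is thus a polynomial in finitely many overlaps, defined up to relabelling the replicas in each monomial. By (10),
$$\Pi_2=(\lambda-1)R_{12}^2,\qquad\Pi_3=\lambda^2\Big(\frac{\kappa^2}2R_{12}^3-R_{12}R_{13}R_{23}\Big).$$

**Lemma 3.** *Let $P$ have a continuous transition of degree $k$. For fixed $J\ge2$, uniformly in $0\le\lambda\le1+\omega$,*
$$\sum_{j=2}^J\nu(\Pi_j)=-\frac1p+O_\prec\Big(\frac up+u^{J-1}\chi_p\Big).$$

*Proof.* By (9) and Lemma 2, $\nu^+(\varepsilon_{12}^2)=1+O_\prec(u)$. So (11) with $g=R_{12}+\varepsilon_{12}/p$ gives
$$\nu^+(\varepsilon_{12}R_{12})-\nu^+(R_{12}^2)=-\frac1p+O_\prec(u/p).$$
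Use (9) to expand the two terms at $w=0$, to orders $J-1$ and $J-2$ respectively. The Taylor polynomials give $\sum_{j\le J}\nu(\Pi_j)$.

Each remainder is a finite combination of $\nu^w$-averages of a monomial in the new spins times $J+1$ overlaps. By the moment bounds, outside an event of probability $O(p^{-D})$ the monomial is at most $p^\eta$ and each overlap is at most $p^\eta u$ in absolute value. Keep two overlaps and bound the other factors in this way. By Cauchy–Schwarz and monotonicity, the remainders are $O_\prec(u^{J-1}\nu^+(R_{12}^2))$. The exceptional event is negligible since $\nu^+(R_{12}^2)\ge1/p$.

The same argument with a single derivative gives $\nu^+(R_{12}^2)-\chi_p\prec u\,\nu^+(R_{12}^2)$. Hence $\nu^+(R_{12}^2)\le2\chi_p$, which completes the proof. ∎

## 5. From $p$ to $p+1$: the proof of Theorem 1

In this section $k=3$. Put $\delta=p^{-1/3}$, $\lambda=1+t\delta$ and $Q_e=R_e/\delta$, and assume $|t|\delta\le\frac12$.

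We treat two kinds of quantity $\Theta_p(t)$ at once.

- **Overlap observables.** $\Theta_p=\nu(f(Q))$, where $f$ is a smooth function of finitely many $Q_e$, and $f$ and its derivatives grow at most polynomially.
- **The free entropy.** $\Theta_p=F_p$. In this case $f=1$, and sums over pairs follow the free entropy convention.

Let $X=\sum_e\varepsilon_eQ_e$, so that $\sum_e\dot K_e=\lambda\delta X$ when a spin is added. Using (10), define
$$a_0=\nu\Big(f\sum_e1\Big),\qquad a_1=\nu\Big(\sum_eQ_e\partial_ef\Big),\qquad a_2=\nu^0(fX^2)=\nu\Big(f\sum_eQ_e^2\Big),$$
$$a_3=\nu^0(fX^3)=\nu\Big(f\Big[\kappa^2\sum_eQ_e^3+6\sum_{a<b<c}Q_{ab}Q_{bc}Q_{ac}\Big]\Big).$$
Since $\sum_e1=\binom n2$, we have $a_0=0$ for an overlap observable and $a_0=\frac12$ for the free entropy.

Every remainder below is bounded by Hölder's inequality, using finitely many moments of the spins and of $Q_{12}$. By Lemma 2(a) and monotonicity, the constants in the $O(\cdot)$ terms of Sections 5.1 and 5.2 are therefore at most $C(|t|+\ln p)^N$. Here $N$ depends only on $f$.

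### 5.1. Existence of the limit

**Step 1: add a spin.** Let $Q^+=Q+\delta^2\varepsilon$. Let $\Theta^+$ be $\nu^+(f(Q^+))$, or the free entropy of the enlarged system. We have
$$f(Q^+)=f(Q)+\delta^2\sum_e\varepsilon_e\partial_ef(Q)+O(\delta^4).$$
Expand the average of the first term to third order in $w$, and that of the second term to first order. For the free entropy, expand $F$ itself to third order. By (9) and (10),
$$\Theta^+-\Theta_p=\frac{\delta^2}2a_2+\delta^3\Big(ta_2+\frac{a_3}6+a_1\Big)+O(\delta^4).\tag{15}$$
In particular, adding a spin changes an overlap observable by $O(\delta^2)$.

**Step 2: restore the normalization.** The enlarged system has SNR $\beta_p=p^{-1}+tp^{-4/3}$ per entry. To obtain $\Theta_{p+1}(t)$ we must lower this to $\beta_{p+1}$, where
$$\beta_{p+1}-\beta_p=-\delta^6\big(1+\tfrac43t\delta+O(\delta^3)\big).$$
We must also multiply the argument of $f$ by $(p/(p+1))^{2/3}=1-\frac23\delta^3+O(\delta^6)$.

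The kernel changes by
$$\frac{\beta_{p+1}-\beta_p}2\Big(\delta^{-4}(Q^+_{ab})^2-\sum_{i\le p+1}(x_i^ax_i^b)^2\Big).$$
This is $O(\delta^2)$ in every $L^j$ along the interpolation, so a first order expansion has error $O(\delta^4)$.

By Step 1, $\nu^+(f(Q^+)\sum_e(Q_e^+)^2)=a_2+O(\delta^2)$. By exchangeability of the sites, the sum over $i$ may be replaced by $(p+1)\varepsilon_{ab}^2$. By (9), $\nu^+(f(Q^+)\sum_e\varepsilon_e^2)=a_0+O(\delta)$. Therefore
$$\Theta_{p+1}-\Theta^+=-\frac{\delta^2}2a_2+\delta^3\Big(-\frac23ta_2+\frac{a_0}2-\frac23a_1\Big)+O(\delta^4).\tag{16}$$

**Step 3: use the symmetry between sites.** Apply (11) with $g=Q_e^+f(Q^+)$ and sum over $e$:
$$\nu^+\Big(f(Q^+)\sum_e\varepsilon_eQ_e^+\Big)=\delta\,\nu^+\Big(f(Q^+)\sum_eQ_eQ_e^+\Big).$$
The right side is $\delta a_2+O(\delta^3)$. Up to $O(\delta^4)$, the left side is
$$\nu^+(f(Q)X)+\delta^2\nu^+\Big(f(Q)\sum_e\varepsilon_e^2+X\sum_e\varepsilon_e\partial_ef(Q)\Big)=\lambda\delta a_2+\delta^2\Big(\frac{a_3}2+a_0+a_1\Big)+O(\delta^3).$$
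Comparing the two sides,
$$ta_2+\frac{a_3}2+a_0+a_1=O(\delta).\tag{17}$$

**Step 4: sum the increments.** When (15) and (16) are added, the terms of order $\delta^2$ cancel. What remains is
$$\Theta_{p+1}-\Theta_p=\frac{\delta^3}3\Big(ta_2+\frac{a_3}2+a_0+a_1\Big)+\frac{\delta^3}6a_0+O(\delta^4).$$
By (17),
$$\Theta_{p+1}-\Theta_p=\frac{a_0}{6p}+O(p^{-4/3}).$$
The error is summable. Hence there is a limit $\Theta_\infty(t)$ with
$$\Big|\Theta_p(t)-\frac{a_0}6\ln p-\Theta_\infty(t)\Big|\le Cp^{-1/3}(|t|+\ln p)^N.\tag{18}$$

Applied to $f=Q_{12}^{2j}$, this shows that every moment of $Q_{12}$ is bounded uniformly in $p$ and in $t$ on compact sets. Repeat Steps 1–4 with these bounds in place of Lemma 2(a). For $t$ in a compact set, the right side of (18) then becomes $Cp^{-1/3}$.

Define
$$M(t)=\lim_p\nu(Q_{12}^2),\qquad\Phi(t)=\frac14+\lim_p\Big(F_p-\frac{\ln p}{12}\Big).$$
With (1), this gives both expansions in (i). The moment bounds give tightness of the overlap array. Convergence on smooth test functions then gives convergence in law.

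By (6) and (9), $\partial_t\nu(Q_{12}^2)$ is bounded on compact sets, uniformly in $p$, so $M$ is continuous. By (8), $\partial_tF_p=\frac14\nu(Q_{12}^2)+O(\delta)$, so $\Phi'=M/4$. Positivity of $M$ is proved in Section 5.3.

### 5.2. Only the skewness matters

Let $P$ and $\tilde P$ have degree $3$, with skewnesses $\kappa$ and $\tilde\kappa$. In the system of $p+1$ spins, replace $\tilde P$ by $P$ one site at a time, as in Lindeberg's method.

Lemma 2(a) applies to all the mixed systems, and Step 1 did not use exchangeability of the sites. We may thus apply (15), treating the replaced site as the added spin. Its prior enters only through $a_3$. Each replacement therefore changes $\Theta^+$ by
$$\frac{\kappa^2-\tilde\kappa^2}{6p}\,\nu\Big(f\sum_eQ_e^3\Big)+O(p^{-4/3}),\tag{19}$$
where $\nu$ refers to the other $p$ spins. The errors sum to $o(1)$, and $\Theta^+-\Theta_p\to0$ at both ends. So the limits agree when $\kappa^2=\tilde\kappa^2$.

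For the free entropy, the average in (19) is $\frac12\nu(Q_{12}^3)$, which is nonnegative by (5). For $f=Q_{12}^2$ it is
$$\nu\big(Q_{12}^2(Q_{12}^3-2Q_{13}^3+Q_{34}^3)\big)=\delta^{10}\,\mathbb E\big\|\langle\mathbf x^{\otimes5}\rangle-\langle\mathbf x^{\otimes2}\rangle\otimes\langle\mathbf x^{\otimes3}\rangle\big\|^2\ge0.$$
This proves (ii).

### 5.3. Leaving the window

Fix $\eta>0$.

*Below the threshold.* Let $\tau=1-\lambda\ge p^\eta\delta$. Lemma 3 with $J=2$ gives $\tau\chi_p=1/p+O_\prec(\delta\chi_p)$. Also, by monotonicity,
$$1\le\mathbb E\langle x_1^2\rangle^2\le\nu^+(\varepsilon_{12}^2)=1+O_\prec(\delta).$$
Solving for $\chi_p$ and integrating (8) from $0$ to $\lambda$,
$$\chi_p=\frac{1+O_\prec(\delta/\tau)}{p\tau},\qquad F_p=-\frac{\ln\tau+\lambda}4+O_\prec(\delta/\tau).\tag{20}$$

*Above the threshold.* Let $\tau=\lambda-1\to0$ with $\tau\ge p^\eta\delta$. Use Lemma 2(c) with $r=1/\ln p$. Since $V\ge c\gamma^3$ on $[0,\gamma_1]$, both maxima are attained at $\gamma=O(\tau)$. By (3), the two bounds are asymptotically equal, and
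$$F_p\sim\frac{p\tau^3}{3(2-\kappa^2)^2}.$$
Apply this at $(1\pm\zeta)\tau$, use convexity of $F_p$, and let $\zeta\to0$. By (8),
$$\chi_p\sim\Big(\frac{2\tau}{2-\kappa^2}\Big)^2.\tag{21}$$

*Transfer to the scaling functions.* As $|t|\to\infty$, choose $p=\lceil|t|^{N'}\rceil$, with $N'$ fixed and so large that the right side of (18) is $o(1/|t|)$. Then (20) or (21) applies with $\eta=1/(2N')$. This gives the asymptotics of $M$ and $\Phi$ in (iii). The function $M$ is nondecreasing by monotonicity, so it is positive everywhere, and $M(t)\ge c/(1+|t|)$.

Finally, let $\lambda_p\to1$ and $t_p=p^{1/3}(\lambda_p-1)$. If $|t_p|\le p^{1/N'}$, the error in (18) is $o(M(t_p))$. Otherwise (20), (21) and the asymptotics of $M$ apply. In both cases $\chi_p\sim p^{-2/3}M(t_p)$. This is much larger than $1/p$, so (1) completes the proof of Theorem 1. ∎

## 6. Multicritical points: the proof of Theorem 2

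Now $k\ge4$ and $\kappa^2=2$. Recall that $u=p^{-\theta}$ and $\omega=u^{k-2}$, and put
$$\mathcal E:=pu^k=u^{3-k}=p^{(k-3)\theta}.$$
Note that $pu\omega^2=1$. By (1), we must show that $\chi_p=u^2p^{o(1)}$ and $F_p=\mathcal Ep^{o(1)}$ on $[1,1+\omega]$.

The upper bounds follow from Lemma 2. Part (a) gives $\chi_p\prec u^2$. With $r=u^{k-3}$ we have $\max\Gamma_r\le Cu^k$, so part (c) gives $F_p\prec\mathcal E$.

For the lower bounds, we show that $\chi_p$ is large slightly above the threshold, and that it cannot drop quickly.

### 6.1. The overlap varies slowly

We claim that
$$\chi_p'(\lambda)\prec u+\frac{\chi_p(\lambda)}\omega\qquad\text{for }|\lambda-1|\le\omega.\tag{22}$$

Use Lemma 3 with $J=k-1$. We have $|\nu(\Pi_2)|\le\omega\chi_p$, and setting $\lambda=1$ in the coefficients of the other $\Pi_j$ costs $O_\prec(\omega\chi_p)$. From now on $\Pi_j$ has these coefficients. Then
$$\sum_{j=3}^{k-1}\nu(\Pi_j)\prec\frac1p+\omega\chi_p.\tag{23}$$

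*Each $\Pi_j$ in (23) vanishes when all overlaps are equal.* To see this, set every $R_e=\gamma$ in (14). By (9) for the denoising model, the result is the Taylor series of $\gamma(2\psi'(\gamma)-\gamma)=-2\gamma V'(\gamma)$. This series starts in degree $k$.

Fix a number of replicas, at least four, that is large enough for all these polynomials. Among the pairs of these replicas let
$$\bar R=\max_e|R_e|,\qquad\Delta=\max_eR_e-\min_eR_e\le2\bar R.$$
Let $\Pi^{\rm s}$ be the average of a polynomial $\Pi$ over permutations of the replicas. It has the same $\nu$-average as $\Pi$. We need two deterministic bounds.

**An upper bound.** If $\Pi$ is homogeneous of degree $j\ge2$ and vanishes on constant arrays, then
$$|\Pi^{\rm s}|\le C\bar R^{\,j-2}\Delta^2.\tag{24}$$
Indeed, at a constant array the partial derivatives of $\Pi^{\rm s}$ are equal by symmetry, and they sum to zero. So the gradient vanishes there, and (24) follows from Taylor's formula.

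**A lower bound.** If $\ell\ge0$ and all $R_e\ge-\ell$, then
$$\Pi_3^{\rm s}\ge c\bar R\Delta^2-C\ell^3.\tag{25}$$
Since $\kappa^2=2$, the polynomial $\Pi_3^{\rm s}$ is the average, over triangles with overlaps $v_1,v_2,v_3$, of
$$\frac{v_1^3+v_2^3+v_3^3}3-v_1v_2v_3=\frac{v_1+v_2+v_3}6\sum_{i<j}(v_i-v_j)^2.$$

Choose a pair $e_0$ with $|R_{e_0}|=\bar R$, a pair $e_2$ with $|R_{e_2}-R_{e_0}|\ge\Delta/2$, and a pair $e_1$ meeting both. Either $|R_{e_1}-R_{e_0}|\ge\Delta/4$, or else $|R_{e_1}|\ge\bar R/2$ and $|R_{e_2}-R_{e_1}|\ge\Delta/4$. So some triangle has $\sum|v_i|\ge\bar R/2$ and $\sum_{i<j}(v_i-v_j)^2\ge\Delta^2/16$.

Every triangle satisfies $\sum v_i\ge\sum|v_i|-6\ell$. Hence $\Pi_3^{\rm s}\ge(c\bar R-C\ell)\Delta^2$. The second term is absorbed by the first unless $\bar R=O(\ell)$, in which case it is $O(\ell^3)$. This proves (25).

Since $\omega\le p^{-2/5}$, Lemma 2(b) allows us to take $\ell=C_D(\ln p/p)^{1/3}$ outside an event of probability $O(p^{-D})$. By Lemma 2(a) we may also assume $\bar R\le C_Du_+=o(1)$. On this good event, (24) shows that the terms with $j\ge4$ in (23) are $o(\bar R\Delta^2)$. Combining (23) and (25),
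$$\nu(\bar R\Delta^2)\prec\frac1p+\omega\chi_p.$$

Finally, (6) and (7) give
$$\chi_p'=\frac p2\,\nu\big(R_{12}^2(R_{12}^2-2R_{13}^2+R_{34}^2)\big)+O_\prec(u^2).$$
This quartic polynomial vanishes on constant arrays. By (24),
$$\chi_p'\prec pu\Big(\frac1p+\omega\chi_p\Big)=u+\frac{\chi_p}\omega,$$
which is (22).

### 6.2. The overlap is large just above the threshold

Fix a small $\zeta>0$, and put
$$\lambda_+=1+\omega p^{-\zeta},\qquad\lambda_-=1-\omega p^{6\zeta}.$$
Since $V\le C\gamma^k$ near $0$ and $k/(k-2)\le2$, the lower bound in Lemma 2(c) gives
$$F_p(\lambda_+)\ge cp(\omega p^{-\zeta})^{k/(k-2)}-C\ge c\,\mathcal Ep^{-2\zeta}.$$

At $\lambda_-$ put $\tau=\omega p^{6\zeta}$. By the weighted arithmetic–geometric mean inequality,
$$\tau\gamma^2+\gamma^k\ge\tau^{(k-3)/(k-2)}\gamma^3\ge u^{k-3}p^{3\zeta}\gamma^3.$$
So $\Gamma_r\le0$ on $[0,\gamma_1]$ for $r=c'u^{k-3}p^{3\zeta}$ with $c'$ small. The upper bound in Lemma 2(c) gives
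$$F_p(\lambda_-)\le C\,\mathcal Ep^{-3\zeta}\ln p.$$

By (8) and convexity,
$$\chi_p(\lambda_+)\ge\frac4p\,\frac{F_p(\lambda_+)-F_p(\lambda_-)}{\lambda_+-\lambda_-}\ge c\,u^2p^{-8\zeta}.\tag{26}$$

### 6.3. Back to the threshold

Integrate (22) over $[2-\lambda_+,\lambda_+]$, which has length $2\omega p^{-\zeta}$. Since $\chi_p$ is nondecreasing,
$$\chi_p(\lambda_+)-\chi_p(2-\lambda_+)\le Cp^{-\zeta/2}\big(u\omega+\chi_p(\lambda_+)\big).$$
We have $u\omega\le u^3$. For small $\zeta$, (26) shows that the right side is $o(\chi_p(\lambda_+))$. Hence
$$\chi_p(\lambda)\ge c\,u^2p^{-8\zeta}\qquad\text{for all }\lambda\ge1-\omega p^{-\zeta}.$$
Integrating (8) from $1-\omega p^{-\zeta}$ to $1$ gives $F_p(\lambda)\ge c\,\mathcal Ep^{-9\zeta}$ for all $\lambda\ge1$. As $\zeta$ is arbitrarily small, Theorem 2 follows. ∎

## 7. Concluding remarks

We have described the SW model at continuous transitions of every finite degree. Generically, the window has width $p^{-1/3}$ and the prior survives in the limit only through $\kappa^2$. At $\kappa^2=2$ the exponents change, and the correction to the replica formula becomes a power of $p$.

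Three questions remain open.

- The function $M$ is constructed as a limit, with a rate of convergence and explicit asymptotics, but we give no closed form for it. For $\kappa=0$ the class contains the Gaussian prior, so a description in the spirit of [11] seems plausible.
- Theorem 2 gives exponents but no limit law. Heuristically, the term $r\gamma^3$ in $\Gamma_r$ reflects free entropy fluctuations of size $\sqrt{p\gamma^3}$. These balance $p\gamma^k$ at $\gamma=p^{-1/(2k-3)}$, which suggests that the rescaled overlap converges to the maximizer of a random potential.
- First order transitions and non-centered priors are not covered.
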